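# Renormalization and polymer models based on fractional Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a polymer in $\mathbb R^3$ that is based on fractional Brownian motion of Hurst index $H$ and attracted by a delta potential at the origin. For every $H\in(\frac13,\frac12)$ we prove that the free energy vanishes like $(\lambda-\lambda_c)^{1/y}$ at the critical point. The exponent $y$ is strictly larger than the value $3H-1$ given by renewal theory. The near-critical Gibbs measures converge to a one-parameter family of point interactions for fractional Brownian motion. The proof is non-perturbative. It rests on an exact renormalization flow for the contact set, controlled by the potential theory of a stable process on the line. In every dimension $d\ge3$ the same results hold when $\epsilon=dH-1>0$ is small, and we compute $y$ up to $O(\epsilon^3)$.

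## 1. Introduction

A long molecule attracted to a fixed point has to trade entropy against binding energy. Under weak attraction it wanders off, and under strong attraction it forms a globule. The singularity of the free energy between these two states identifies the universality class of the chain.

For Markovian chains the transition is well understood. Brownian motion in $\mathbb R^3$ with a delta potential was solved by Cranston, Koralov, Molchanov and Vainberg [3]; see also [6, 14]. Cranston, Molchanov and Squartini [4] treated $\alpha$-stable processes in $\mathbb R^d$. For $d/2<\alpha<d$, Li and Li [9] then found the Dirichlet forms of the globular and critical states and proved that the former converge to the latter. In their model the free energy at parameter $\gamma>0$ is a multiple of $\gamma^{\alpha/(d-\alpha)}$. Put $H=1/\alpha$, so that the density of a return at time $t$ is of order $t^{-dH}$. The result then reads
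$$
\text{free energy}\approx(\text{distance to the critical point})^{1/\epsilon},\qquad \epsilon:=dH-1 .\tag{1.1}
$$
The same law holds for all renewal pinning models with return probabilities $\sim ct^{-1-\epsilon}$, $0<\epsilon<1$ [7]. Rigorous work on chains with memory has stayed close to this structure. Laplacian pinning reduces to a Markov renewal process [2], and rapidly decaying interactions between contacts leave the exponent unchanged [17].

The other basic self-similar generalization of Brownian motion is fractional Brownian motion. In $\mathbb R^3$ and for $\frac13\le H\le\frac12$, it serves as a Gaussian model of the chains between the crumpled globule and the ideal polymer [18]. It has no generator, and its contacts interact on all scales. David, Duplantier and Guitter [5] studied delta potentials for such self-similar Gaussian objects as formal power series, and proved renormalizability to all orders. They predicted that for small $\epsilon>0$ the transition is governed by a non-trivial fixed point with its own exponents. Two-loop terms were computed in [16]. To our knowledge, no non-Markovian case of this prediction has been proved beyond formal series.

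We prove it for polymers, and in three dimensions we need no small parameter. Theorem 2.1 covers every subdiffusive index at which there is a transition, and it shows that **(1.1) fails for all of them**. The partition function at the critical point still grows like $N^\epsilon$. The free energy, however, is governed by a second exponent $y>\epsilon$. Theorem 2.2 constructs the near-critical scaling limits, which take the place of the point interactions of [3, 4, 9]. Theorem 2.3 gives the first anomalous term of the $\epsilon$-expansion in every dimension $d\ge3$.

The method is to cut the contact set at its largest gap. This yields a closed quadratic equation for a measure on compact sets, with the logarithm of the gap as time. The two pieces interact through a Gaussian determinant. For $H<\frac12$, the conditional covariances of fractional Brownian motion are Green functions of the $(1+2H)$-stable process on the line. This gives an explicit Hölder estimate for the interaction, good enough to show that the flow has exactly one expanding direction.

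Removing intervals in order of length is an old idea, going back to [1]. It also underlies min-driven coagulation [12] and the sector decomposition of [5]. The asymptotic independence of well separated clusters appears in [5, 15]. What is new here is the closed flow, the estimate of Proposition 3.1, and their consequences.

We work with the standard discrete $\delta$-pinning. The range $H>\frac12$ is not treated, since the stable process is then unavailable. We have no closed formula for $y$.

The paper is organized as follows. The results are stated in §2. The interaction is estimated in §3 and the flow is analysed in §4. The three theorems are proved in §5, §6 and §7. Facts on stable processes and some numerical inequalities are collected in two appendices.

### Notations

We write $\xi(f):=\int f\,d\xi$, and $\#B$ for the cardinality of $B$. The symbols $\lesssim$ and $\approx$ mean one-sided and two-sided bounds up to constants depending on $d$ and $H$. For a kernel $G$ and a finite set $D$, $G|_D$ is the matrix $(G(x,x'))_{x,x'\in D}$.

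## 2. Critical exponents and point interactions

Let $X$ have $d$ independent coordinates, each a fractional Brownian motion with $X^i_0=0$ and $\mathbf E(X^i_t-X^i_{t'})^2=|t-t'|^{2H}$. For a finite set $B\subset\mathbb R$, let $\Sigma_B$ be the covariance matrix of the successive increments of $X^1$ along $B$. Put
$$W(B):=(\det\Sigma_B)^{-d/2},$$
with $W=1$ on singletons. For $\lambda>0$ the partition function is
$$
Z_N(\lambda):=\mathbf E\prod_{n=1}^N\big(1+\lambda(2\pi)^{d/2}\delta_0(X_n)\big)=\sum_{0\in B\subset\{0,\dots,N\}}\lambda^{\#B-1}W(B).
$$
Under the Gibbs measure $\mathbf P_{\lambda,N}$, the contact set $\mathcal A$ equals $B$ with probability proportional to the corresponding term. Given $\mathcal A$, the path is $X$ conditioned to vanish on $\mathcal A$.

By Fischer's determinant inequality, the sum restricted to $\max B=N$ is supermultiplicative in $N$. Hence the free energy
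$$F(\lambda):=\lim_{N\to\infty}N^{-1}\log Z_N(\lambda)\ge0$$
exists. The same inequality compares the model with a renewal one, and shows that $F>0$ for all $\lambda$ if $dH\le1$.

**Theorem 2.1.** *Let $d=3$, $\frac13<H<\frac12$ and $\epsilon=3H-1$. There exist $\lambda_c\in(0,\infty)$ and an exponent $y=y(H)$ with*
$$\epsilon<y<\tfrac12$$
*such that the following hold.*

1. *(Critical state.) $N^{-\epsilon}Z_N(\lambda_c)$ converges to a positive constant, and $\mathbf E_{\lambda_c,N}\,\#\mathcal A\approx N^y$.*
2. *(Globular states.) $F(\lambda)>0$ if and only if $\lambda>\lambda_c$, and $F(\lambda)\approx(\lambda-\lambda_c)^{1/y}$ as $\lambda\downarrow\lambda_c$.*
3. *(Diffusive states.) For $\lambda<\lambda_c$, $Z_\infty(\lambda):=\sup_NZ_N(\lambda)$ is finite, and $Z_\infty(\lambda)\approx(\lambda_c-\lambda)^{-\epsilon/y}$ as $\lambda\uparrow\lambda_c$.*

The proof also gives $y\le\epsilon\,(1+9(1-2H)^2)$. Thus $y$ tends to the Brownian value $\frac12$ as $H\uparrow\frac12$.

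**Theorem 2.2.** *In the setting of Theorem 2.1 there is a law $\mathbf P_0$ of a triple $(X,\mathcal Z,L)$, consisting of a continuous path on $[0,1]$, a compact subset of $[0,1]$ and a non-negative number, with the following properties.*

1. *$\mathbf E_0L>0$, and $\mathbf E_0e^{\gamma L}<\infty$ for all $\gamma\in\mathbb R$.*
2. *For every $\gamma\in\mathbb R$ and $\lambda_N:=\lambda_ce^{\gamma N^{-y}}$, the law of $(N^{-H}X_{N\cdot},\ \mathcal A/N,\ \#\mathcal A/N^y)$ under $\mathbf P_{\lambda_N,N}$ converges weakly to*
$$\mathbf P_\gamma:=\frac{e^{\gamma L}}{\mathbf E_0e^{\gamma L}}\,\mathbf P_0 .$$
3. *Given $(\mathcal Z,L)$, the path is fractional Brownian motion conditioned to vanish on $\mathcal Z$. Moreover $\mathbf P_0(\max\mathcal Z\le t)=t^\epsilon$ for $0\le t\le1$.*

Paths carry the uniform topology and sets the Hausdorff topology. Under every $\mathbf P_\gamma$ the path returns to the origin almost surely. The free process never does, since $dH>1$, so the two laws are mutually singular.

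**Theorem 2.3.** *For every $d\ge3$ there is $\epsilon_d>0$ such that the conclusions of Theorems 2.1 and 2.2 hold whenever $\epsilon=dH-1\in(0,\epsilon_d)$. As $\epsilon\downarrow0$,*
$$
y=\epsilon+2\epsilon^2\int_0^1\Big[\big(1-\vartheta(t)^2\big)^{-d/2}-1\Big]\frac{dt}t+O(\epsilon^3),\qquad \vartheta(t):=\frac{1+t^{2/d}-(1+t)^{2/d}}{2t^{1/d}} .
$$

## 3. Interaction between contact sets

Until §7 we take $d=3$ and write $\sigma:=\frac12-H\in(0,\frac16)$, so that $\epsilon=\frac12-3\sigma$.

Let $\mathcal K$ be the family of compact subsets of $[0,\infty)$ that contain $0$. Put
$$o:=\{0\},\qquad |B|:=\max B,\qquad B^\dagger:=|B|-B,\qquad B\oplus_tD:=B\cup(|B|+t+D).$$
Let $\rho(B,B')$ be the larger of the Hausdorff distances from $B$ to $B'$ and from $B^\dagger$ to $B'^\dagger$. This metric is equivalent to the Hausdorff one. It satisfies $\rho(B,o)=|B|$ and
$$
\rho(B\oplus_tD,B'\oplus_{t'}D')\le\rho(B,B')+\rho(D,D')+|t-t'|.\tag{3.1}
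$$
For finite $B,D\in\mathcal K$ define
$$J(B,D):=\frac{W(B\oplus_1D)}{W(B)W(D)} .$$
Then $J(o,o)=1$ and $J(B,D)=J(D^\dagger,B^\dagger)$. By scaling,
$$
W(B\oplus_tD)=t^{-1-\epsilon}J(B/t,D/t)\,W(B)W(D).\tag{3.2}
$$
For a Markovian chain, $J$ would be identically $1$. Set
$$
A:=74\,\sigma^2(1-2\sigma)(1-4\sigma)^{\frac{1-4\sigma}{2\sigma}},\qquad K(x):=e^{5\sigma^2}\Big(1+\frac{A\sqrt x}{1-7.2\,\sigma^2}\Big).
$$

**Proposition 3.1.** *The function $J$ extends continuously to $\mathcal K^2$, and*
$$
1\le J(B,D)\le K(|B|\wedge|D|),\qquad|\log J(B,D)-\log J(B',D)|\le A\sqrt{\rho(B,B')} .
$$
*The second estimate also holds in the variable $D$.*

*Proof.* We use the conditional covariances $G_B$ and $G_+$, the constant $c_H$ and the Poisson kernel $\mathsf P$ of Appendix A.

*Step 1.* This step is valid for every $H<\frac12$. Let $0\in B\subset B'\subset(-\infty,0]$ be finite, with every point of $B'$ within distance $\delta$ of $B$. Let $D\subset[1,\infty)$ be finite. We claim that
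$$
0\le\log\det G_B|_D-\log\det G_{B'}|_D\le\omega(\delta):=\int_0^\delta\Omega(x)\frac{dx}x,\tag{3.3}
$$
where
$$
\Omega(x):=c^2\int_0^x\psi(v)^2\,d(v^{2H}),\qquad\psi(v):=\int_v^\infty w^{\sigma-1}(1+w)^{\sigma-2}dw,\qquad c:=\frac{(1-\sigma)\sin\pi\sigma}{\pi c_H}.
$$

The kernel $R:=G_B-G_{B'}$ is positive semidefinite of finite rank, which gives the lower bound. Write $R=\sum_jh_j\otimes h_j$, with each $h_j$ in the span of the functions $R(\cdot,x')$. Since $\log\det(I+M)\le\operatorname{tr}M$ and $G_{B'}|_D\ge G_+|_D$, the middle term of (3.3) is at most
$$\sum_jh_j^{\mathsf T}(G_+|_D)^{-1}h_j .$$

Define
$$
k(x,u):=c_H\,(x/u)^{1-\sigma}(u-x)^{-\sigma}1_{\{u>x\}},\qquad\phi(u,w):=c\,(u/w)^{1-\sigma}(u+w)^{\sigma-2}.
$$
The substitution $v=xx'/u$ in (A.2) and a beta integral give
$$
G_+(x,x')=\int k(x,u)k(x',u)\,du,\qquad\mathsf P(x,w)=\int k(x,u)\phi(u,w)\,du .
$$
By Lemma A.1, it follows that for $x\ge1$,
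$$h_j(x)=\int_1^\infty k(x,u)\phi_j(u)\,du,\qquad\phi_j(u):=\int_0^\infty\phi(u,w)h_j(-w)\,dw .$$
The functions $k(x,\cdot)$, $x\in D$, have Gram matrix $G_+|_D$. Bessel's inequality therefore yields $h_j^{\mathsf T}(G_+|_D)^{-1}h_j\le\int_1^\infty\phi_j^2$.

Lemma A.1 also gives $R(-w,-w')\le(\delta\wedge w\wedge w')^{2H}$. Hence
$$
\sum_j\phi_j(u)^2=\iint\phi(u,w)\phi(u,w')R(-w,-w')\,dw\,dw'\le\int_0^\delta\Big(\int_t^\infty\phi(u,w)\,dw\Big)^2d(t^{2H}).
$$
The inner integral equals $c\,u^{\sigma-1}\psi(t/u)$, so the right side is $u^{-1}\Omega(\delta/u)$. Integrating over $u\ge1$ proves (3.3).

*Step 2.* We show that
$$
\tfrac32\,\Omega(x)\le\min\big(\tfrac12A\sqrt x,\ 3.6\,\sigma^2\big).\tag{3.4}
$$
Let $\chi$ be a random variable with $P(\chi>w)=(1+w)^{\sigma-2}$. Then $\psi(v)=\sigma^{-1}E(\chi^\sigma-v^\sigma)_+$. Maximizing over $v$ inside the expectation gives
$$
v^{\frac14-\sigma}\psi(v)\le4(1-4\sigma)^{\frac{1-4\sigma}{4\sigma}}E\chi^{1/4},\qquad E\chi^{1/4}=\frac{\Gamma(\frac54)\Gamma(\frac74-\sigma)}{\Gamma(2-\sigma)} .
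$$
By Lemma B.1(1), $c^2(E\chi^{1/4})^2\le0.77\sigma^2$. Therefore
$$
\tfrac32\Omega(x)\le\tfrac32\cdot16\cdot0.77\,\sigma^2(1-4\sigma)^{\frac{1-4\sigma}{2\sigma}}\cdot2H\int_0^xv^{-1/2}dv\le\tfrac12A\sqrt x .
$$
Next, Hardy's inequality gives
$$
\int_0^\infty\psi^2v^{2H-1}dv\le\frac4{(2H)^2}\int_0^\infty\psi'^2v^{2H+1}dv=\frac4{(2H)^2(3-2\sigma)} .
$$
Hence $\Omega(\infty)\le\frac94c^2$. Since $c^2\le1.06\sigma^2$ by Lemma B.1(1), (3.4) follows.

Put $A':=A/(1-7.2\sigma^2)$. The right side of (3.4) is at most $\frac12A'\sqrt x/(1+A'\sqrt x)$. Integrating against $dx/x$, we obtain
$$
\tfrac32\omega(\delta)\le A\sqrt\delta,\qquad e^{\frac32\omega(\delta)}\le1+A'\sqrt\delta .\tag{3.5}
$$

*Step 3.* In the situation of Step 1, $W(B\cup D)=W(B)(\det G_B|_D)^{-3/2}$. So adding points within distance $\delta$ to the left set, without changing the gap, increases $\log J$ by an amount in $[0,\frac32\omega(\delta)]$. By reflection the same is true for the right set. In particular $J\ge J(o,o)=1$.

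Given finite $B,B'\in\mathcal K$, align their right endpoints and compare each with the union. Together with (3.5), this gives the Hölder estimate, and hence the extension to $\mathcal K^2$.

Finally, $J(B,o)\le G_+(1,1)^{-3/2}\le e^{5\sigma^2}$ by (A.3). Thus
$$J(B,D)\le e^{5\sigma^2}e^{\frac32\omega(|D|)}\le K(|D|),$$
and by reflection $J(B,D)\le K(|B|)$. ∎

## 4. The renormalization flow

### 4.1. Cutting at the largest gap

Define $s_1<s_2<\cdots$ by
$$\epsilon^{-1}e^{-\epsilon s_k}=\sum_{j\ge k}j^{-1-\epsilon}.$$
Comparison with integrals gives $k-\frac12\le e^{s_k}\le k$. Put $\ell(s):=k$ on $[s_k,s_{k+1})$ and $\tau(s):=e^{-s}\ell(s)$. Then
$$
\tfrac12\le\tau(s)\le2,\qquad|\tau(s)-1|\le e^{-s}.\tag{4.1}
$$

For a finite set $B\subset\mathbb Z$ in $\mathcal K$, give each gap of length $k$ an independent mark in $[s_k,s_{k+1})$, with probability density $k^{1+\epsilon}e^{-\epsilon u}$. Let $\mu^\lambda_s(\{B\})$ be $\lambda^{\#B}W(B)$ times the probability that all marks are at most $s$. Thus $\mu^\lambda_{s_{k+1}}$ is the weight $\lambda^{\#B}W(B)$ restricted to sets with all gaps at most $k$. Cutting at the largest mark and using (3.2), we find
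$$
\mu_s^\lambda=\lambda\delta_o+\int_{s_1}^se^{-\epsilon u}\iint J\Big(\frac B{\ell(u)},\frac D{\ell(u)}\Big)\,\delta_{B\oplus_{\ell(u)}D}\ \mu^\lambda_u(dB)\,\mu^\lambda_u(dD)\,du .\tag{4.2}
$$

For signed measures on $\mathcal K$ define
$$
T_t\xi(f):=e^{-\epsilon t}\int f(e^{-t}B)\,\xi(dB),
$$
$$
Q_\tau(\xi,\xi')(f):=\frac12\iint J\Big(\frac B\tau,\frac D\tau\Big)f(B\oplus_\tau D)\,\big[\xi(dB)\xi'(dD)+\xi'(dB)\xi(dD)\big].
$$
In terms of $\nu^\lambda_s:=T_s\mu^\lambda_s$, equation (4.2) becomes
$$
\partial_s\nu=\mathcal T\nu+Q_{\tau(s)}(\nu,\nu).\tag{4.3}
$$
Here and below, $\partial_s\xi=\mathcal T\xi+\varrho$ means $\xi_s=T_{s-t}\xi_t+\int_t^sT_{s-u}\varrho_u\,du$.

We use two norms. The first is $\|\xi\|_V:=|\xi|(V)$, with $V(B):=1+|B|$. For the second, let $\mathcal F(c_1,c_2)$ be the class of functions with
$$
|f(B)-f(B')|\le\sqrt{\rho(B,B')}\,\Big(c_1+c_2\sqrt{|B|\wedge|B'|}\Big).
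$$
Such a function satisfies $|f(B)-f(o)|\le c_1\sqrt{|B|}$. Put
$$\|\xi\|:=\sup\{|\xi(f)|:f\in\mathcal F(1,1),\ |f(o)|\le1\}.$$
Then $\|\xi\|\le2\|\xi\|_V$. For $\xi\ge0$ we have $\|\xi\|=\xi(1+\sqrt{|B|})$. Convergence of positive measures in $\|\cdot\|$ implies weak convergence.

**Lemma 4.1.** *For $\tau,\tau'\in[\frac12,2]$,*
$$
\|Q_\tau(\xi,\xi')\|_V\lesssim\|\xi\|_V\|\xi'\|_V,\qquad\|Q_\tau(\xi,\xi')\|\lesssim\|\xi\|_V\|\xi'\|,
$$
$$
\|(Q_\tau-Q_{\tau'})(\xi,\xi')\|\lesssim|\tau-\tau'|^{1/2}\|\xi\|_V\|\xi'\|_V .
$$

*Proof.* By Proposition 3.1 and (3.1), the integrand in the first estimate is
$$\lesssim K(|B|\wedge|D|)(1+|B|+|D|)\lesssim V(B)V(D).$$
Since $\rho(B/\tau,B/\tau')\lesssim|\tau-\tau'||B|$, the integrand in the third obeys the same bound with an extra factor $|\tau-\tau'|^{1/2}$.

For the second estimate, let $f\in\mathcal F(c_1,c_2)$ and $|B|\le|B'|$. Then
$$
\begin{aligned}
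&|J(B,D)f(B\oplus_1D)-J(B',D)f(B'\oplus_1D)|\\
&\qquad\le K(|D|)\sqrt{\rho(B,B')}\,\Big[c_1+c_2\sqrt{|B\oplus_1D|}+A\,|f(B\oplus_1D)|\Big].
\end{aligned}\tag{4.4}
$$
Also $\sqrt{|B\oplus_1D|}\le\sqrt{|B|}+\sqrt{1+|D|}$. So, as a function of $B$, the integrand is a multiple $O(V(D))$ of a test function for $\|\cdot\|$. The same computation applies with the two sides exchanged, and for general $\tau$. ∎

By the first estimate, (4.2) is an ordinary differential equation with bounded quadratic right side in the norm $\|\cdot\|_V$. Its Picard iterates increase to $\mu^\lambda_s$. Hence $\mu^\lambda$ is its unique solution, and depends continuously on $\lambda$, until the norm explodes.

### 4.2. The critical point

We fix the constants
$$
r:=\epsilon+\frac\sigma3,\quad\Delta:=1+\epsilon-2r,\quad\bar M:=\frac r\Delta,\quad\bar K:=K(\bar M),\quad\bar P:=\sqrt{\frac{2r}{(1-\sigma)\Delta}} .
$$
Note that $\bar M\le1$ and $1+\bar M\le1/\Delta$. Lemma B.1(2) gives
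$$
\epsilon\bar K<r,\qquad\bar K\le1+17\sigma^2<\tfrac32,\qquad10\,\epsilon K(8)<4(1+\epsilon).\tag{4.5}
$$
Write $m_s:=\nu^\lambda_s(1)$ and $M_s:=\nu_s^\lambda(|B|)/m_s$. Define
$$
\lambda_c:=\sup\{\lambda:\ m_s\le\epsilon\text{ for all }s\}.
$$

**Lemma 4.2.** *We have $0<\lambda_c<\infty$. For $\lambda\le\lambda_c$ the flow is global, with $m_s\le\epsilon$ and $M_s\le4$. There is $s_0$ such that for $s\ge s_0$ and all $\lambda\le\lambda_c$,*
$$M_s\le\bar M,\qquad\dot m_s\le-\epsilon m_s+\tfrac32m_s^2 .$$
*At $\lambda=\lambda_c$, moreover, $m_s\ge\frac23\epsilon$ for $s\ge s_0$.*

*Proof.* Since $K$ is concave, Proposition 3.1 and Jensen's inequality give
$$
m^2\le\dot m+\epsilon m\le K(M/\tau)\,m^2 .\tag{4.6}
$$
To test (4.3) against $|B|$, use $J\cdot(|B|+\tau+|D|)\le(|B|+\tau)K(|D|/\tau)+|D|K(|B|/\tau)$. Combining the result with the lower bound in (4.6), we find that while $m\le\epsilon$,
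$$
\dot M\le-(1+\epsilon)M+\epsilon K(M/\tau)(2M+\tau).\tag{4.7}
$$
By (4.1) and (4.5), the right side is negative at $M=4$. As $M_{s_1}=0$, we have $M\le4$ while $m\le\epsilon$, and there is no explosion during that time.

If $m$ is below $\epsilon/K(8)$ at such a time, it decreases afterwards by (4.6). Since $m_{s_1}=\lambda e^{-\epsilon s_1}$, we get $0<\lambda_c<\infty$. The measures increase with $\lambda$, and monotone convergence covers $\lambda=\lambda_c$.

For $\tau=1$, the right side of (4.7) is also negative at $\bar M$, because $\epsilon\bar K<r$. After division by $M$ it is convex in $\log M$, so it is negative on all of $[\bar M,4]$. This persists for $\tau$ near $1$. Hence $M_s\le\bar M$ for $s\ge s_0$, uniformly in $\lambda\le\lambda_c$. The bound on $\dot m$ follows from (4.6) and $\bar K<\frac32$.

Suppose that $\lambda=\lambda_c$ and $m_s<\frac23\epsilon$ for some $s\ge s_0$. Then $m\to0$, so $m_t<\epsilon/K(8)$ for some $t$. The inequality $m\ge\epsilon$ is preserved by (4.6), so $m<\epsilon$ on $[s_1,t]$. By continuity, both strict inequalities hold for a slightly larger $\lambda$. For that $\lambda$ we would have $m\le\epsilon$ forever, contradicting the definition of $\lambda_c$. ∎

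### 4.3. The linearized flow

Call a family $(\bar\nu_s,\tau_s)_{s\ge s_0}$ of positive measures and numbers *admissible* if
$$
\tfrac23\epsilon\le\bar\nu_s(1)\le\epsilon,\qquad\bar\nu_s(|B|)\le\bar M\,\bar\nu_s(1),\qquad|\tau_s-1|\le e^{-s_0}.
$$
Let $U_{s,t}$ be the propagator of
$$
\partial_s\xi=\mathcal T\xi+2Q_{\tau_s}(\bar\nu_s,\xi).\tag{4.8}
$$
It preserves positivity. Let $p_s$ be $U_{s,s_0}\delta_o$ normalized to mass one, and put
$$
y_s:=-\epsilon+2Q_{\tau_s}(\bar\nu_s,p_s)(1),\qquad\Pi_s\xi:=\xi-\xi(1)p_s .
$$
Then $U_{s,t}p_t=\exp(\int_t^sy_u\,du)\,p_s$. Since $J\ge1$, we have $y_s\ge\epsilon/3$. The next lemma says that all other directions contract.

**Lemma 4.3.** *If $s_0$ is large enough, there is $\eta\in(0,\frac12)$ such that, uniformly over admissible families and $s\ge t\ge s_0$,*
$$
\|p_s\|_V\lesssim1,\qquad\|\Pi_sU_{s,t}\xi\|\lesssim e^{-\eta(s-t)}\|\xi\| .
$$

*Proof.* We compute with $\tau_s=1$. The numerical inequalities that we use are strict, so they survive when $|\tau_s-1|\le e^{-s_0}$ and $s_0$ is large.

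*Step 1.* Let $x_s:=p_s(|B|)$, so that $x_{s_0}=0$. As in (4.7),
$$
\dot x\le-x+2\epsilon\big[(\bar K-1)x+\bar K+\bar MK(x)\big].
$$
From $\sqrt{\bar Mx}\le\frac12(\bar M+x)$ we get $\bar MK(x)\le\bar K\bar M+\frac12(\bar K-1)x$. Since $\epsilon(\bar K-1)<\sigma/3$, this yields
$$\dot x<-(1-\sigma)x+2r/\Delta .$$
Therefore $x_s\le\bar P^2$ and $p_s(\sqrt{|B|})\le\bar P$.

*Step 2.* For a solution $\xi_s$ of (4.8), the product rule shows that $\zeta_s:=\Pi_s\xi_s$ solves
$$
\partial_s\zeta=\mathcal T\zeta+2\Pi_sQ_1(\bar\nu_s,\zeta).\tag{4.9}
$$
We follow the action of the two terms on a test function $f\in\mathcal F(c_1,c_2)$.

The adjoint of $T_t$ multiplies $c_1$ by $e^{-(\epsilon+1/2)t}$ and $c_2$ by $e^{-(\epsilon+1)t}$.

The adjoint of the second term sends $f$ to
$$
B\mapsto\int\big[J(B,D)\tilde f(B\oplus_1D)+J(D,B)\tilde f(D\oplus_1B)\big]\,\bar\nu_s(dD),\qquad\tilde f:=f-p_s(f).
$$
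By Step 1, $|\tilde f(B)|\le c_1(\sqrt{|B|}+\bar P)$. The functions $K(x)$ and $K(x)\sqrt{1+x}$ are increasing and concave, so
$$
\bar\nu_s\big(K(|D|)\big)\le r,\qquad\bar\nu_s\big(K(|D|)\sqrt{1+|D|}\big)\le r\Delta^{-1/2}.
$$
By (4.4), the image of $f$ lies in $\mathcal F(c_1',c_2')$, where
$$
c_1'=2r(1+A\bar P)c_1+2r\Delta^{-1/2}(c_2+Ac_1),\qquad c_2'=2r(c_2+Ac_1).
$$

Expand the solution of (4.9) in its Dyson series, which converges in $\|\cdot\|_V$. The parameters $(c_1,c_2)$ add under sums and integrals of functions. Thus for $f\in\mathcal F(1,1)$ we have $\zeta_s(f)=\zeta_t(\hat f)$, where $\hat f$ lies in the class with parameters $e^{(s-t)\mathbf M}(1,1)^{\mathsf T}$ and
$$
\mathbf M:=\begin{pmatrix}-\frac73\sigma+2rA(\bar P+\Delta^{-1/2})&2r\Delta^{-1/2}\\[2pt]2rA&-\Delta\end{pmatrix}.\tag{4.10}
$$
By Lemma B.1(3), both eigenvalues of $\mathbf M$ are negative. Since $\zeta_t(1)=0$, the value $\hat f(o)$ plays no role. Finally $\|\zeta_t\|\lesssim\|\xi_t\|$, which completes the proof. ∎

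If a source $\varrho_s$ is added to (4.8), then by Lemma 4.1 the mass $a_s:=\xi_s(1)$ obeys
$$
\dot a_s=y_sa_s+O\big(\|\Pi_s\xi_s\|+\|\varrho_s\|\big).\tag{4.11}
$$

### 4.4. The fixed point

Write $\nu_s:=\nu_s^{\lambda_c}$. In the next statement and afterwards, $U$, $p_s$ and $y_s$ refer to the family $(\nu_s,\tau(s))$. Equation (4.8) then makes sense for all $s\ge s_1$, and we put $\theta_s:=e^{-\epsilon s_1}U_{s,s_1}\delta_o$.

**Proposition 4.4.** *There are positive measures $\nu^*,p^*$ and constants $y,c_*>0$ such that*
$$
\|\nu_s-\nu^*\|+\|p_s-p^*\|+|y_s-y|\lesssim e^{-\eta s},\qquad\|e^{-ys}\theta_s-c_*p^*\|\to0 .
$$
*The measure $\nu^*$ is a stationary solution of (4.3) with $\tau=1$. The measure $e^{ys}p^*$ solves the linearization at $\nu^*$. For $s\ge t\ge s_1$,*
$$
\|U_{s,t}\xi\|\lesssim e^{y(s-t)}\|\xi\|,\qquad\|U_{s,t}\xi\|_V\lesssim e^{y(s-t)}\|\xi\|_V .\tag{4.12}
$$

*Proof.* *Step 1.* Fix $h>0$. The difference $\xi_s:=\nu_{s+h}-\nu_s$ is bounded. It solves (4.8) for the admissible family $(\frac12(\nu_s+\nu_{s+h}),\tau(s))$, with the source
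$$\varrho_s=(Q_{\tau(s+h)}-Q_{\tau(s)})(\nu_{s+h},\nu_{s+h}),\qquad\|\varrho_s\|\lesssim e^{-s/2}.$$
Lemma 4.3 for this family and Duhamel's formula give $\|\Pi_s\xi_s\|\lesssim e^{-\eta s}$. By (4.11), $\dot a_s=y_sa_s+O(e^{-\eta s})$, with a coefficient that is at least $\epsilon/3$. A bounded solution of such an equation is $O(e^{-\eta s})$. Hence
$$\|\nu_{s+h}-\nu_s\|\lesssim e^{-\eta s}\quad\text{uniformly in }h .$$
The sets $\{|B|\le x\}$ are compact and the first moments are bounded. So $\nu_s$ converges to a positive measure $\nu^*$ with finite first moment.

*Step 2.* The measure $p'_s:=p_{s+h}$ solves
$$\partial_sp'=\mathcal Tp'+2Q_{\tau(s)}(\nu_s,p')-y_{s+h}\,p'+\varrho_s,$$
where $\|\varrho_s\|\lesssim e^{-\eta s}$ by Step 1 and Lemma 4.1. Apply $\Pi_s$ to Duhamel's formula. Since $\Pi_sp'_s=p_{s+h}-p_s$ and $y_{s+h}\ge\epsilon/3$, Lemma 4.3 gives $\|p_{s+h}-p_s\|\lesssim e^{-\eta s}$. This yields $p^*$. Lemma 4.1 then gives the convergence of $y_s$ and allows us to pass to the limit in both equations.

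*Step 3.* Lemma 4.3 and (4.11) give the first bound in (4.12). They also show that $e^{-ys}\theta_s$ converges to a multiple of $p^*$. This multiple is positive because $\theta_{s_0}\gtrsim\delta_o$.

For a positive solution $\xi_s$ and $s\ge s_0$,
$$\frac d{ds}\xi_s(|B|)\le-\Delta\,\xi_s(|B|)+O(\|\xi_s\|).$$
This gives the second bound in (4.12). The interval $[s_1,s_0]$ only affects the constants. ∎

**Remark 4.5.** Step 1 also shows that $\nu^*$ is the only admissible stationary solution. Thus $\nu^*$ and $y$ are determined by the continuum kernel $J$ alone. The lattice has entered only through (4.1).

**Lemma 4.6.** *There is $\beta>0$ such that, whenever $|\lambda-\lambda_c|e^{ys}\le\beta$,*
$$
\|\nu^\lambda_s-\nu_s-(\lambda-\lambda_c)\theta_s\|_V\lesssim\big(|\lambda-\lambda_c|e^{ys}\big)^2 .
$$
*In particular $\theta_s=\partial_\lambda\nu^\lambda_s|_{\lambda=\lambda_c}$.*

*Proof.* The difference $\xi:=\nu^\lambda-\nu$ satisfies
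$$\xi_s=(\lambda-\lambda_c)\theta_s+\int_{s_1}^sU_{s,u}Q_{\tau(u)}(\xi_u,\xi_u)\,du .$$
By (4.12), the function $w_s:=e^{-ys}\|\xi_s\|_V$ obeys
$$w_s\le C|\lambda-\lambda_c|+C\int_{s_1}^se^{yu}w_u^2\,du .$$
For small $\beta$, continuity gives $w_s\le2C|\lambda-\lambda_c|$ in the stated range. Inserting this in the integral proves the claim. ∎

## 5. Proof of Theorem 2.1

Write $z_N(\lambda):=\lambda Z_N(\lambda)$ and $S:=\log2N$. Since $S\ge s_{N+1}$,
$$
z_N(\lambda)=(2N)^\epsilon\,\nu^\lambda_S\big(|B|\le\tfrac12\big).\tag{5.1}
$$

### 5.1. Critical state

Stationarity reads
$$\nu^*=T_t\nu^*+\int_0^tT_uQ_1(\nu^*,\nu^*)\,du .$$
The integral is carried by $\{|B|\ge e^{-t}\}$. Hence $\nu^*(|B|<xe^{-t})=e^{-\epsilon t}\nu^*(|B|<x)$ for $x\le1$, that is,
$$
\nu^*(|B|<x)=c_0x^\epsilon,\qquad0<x\le1 .\tag{5.2}
$$
Here $c_0>0$, because $\nu^*\ge T_t\nu^*$ for all $t$. So $\{|B|\le\frac12\}$ is a continuity set of $\nu^*$, and (5.1) gives $z_N(\lambda_c)\sim c_0N^\epsilon$.

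Next, $\theta_s(1)\approx\|\theta_s\|_V\approx e^{ys}$ and $\theta_s\ge T_h\theta_{s-h}$. For a large fixed $h$, Markov's inequality gives $\theta_s(|B|\le\frac12)\approx e^{ys}$ for large $s$. By (5.1) and Lemma 4.6,
$$
z_N'(\lambda_c)\approx N^{\epsilon+y}.\tag{5.3}
$$
Since $\mathbf E_{\lambda_c,N}\#\mathcal A=\lambda_cz'_N(\lambda_c)/z_N(\lambda_c)$, assertion (1) follows.

### 5.2. Globular states

For $\lambda\le\lambda_c$, (5.1) gives $z_N\lesssim N^\epsilon$, so $F=0$. Now let $\lambda>\lambda_c$ be close to $\lambda_c$.

*Lower bound.* Join $n$ sets of diameter at most $N$ by gaps in $(N,2N]$. The pieces can be recovered from the result, whose diameter is at most $3nN$. By (3.2) and $J\ge1$,
$$
F(\lambda)\ge\frac1{3N}\log\frac{z_N(\lambda)}{4N^\epsilon}.
$$
By convexity and (5.3), $z_N(\lambda)\gtrsim(\lambda-\lambda_c)N^{\epsilon+y}$. Taking $N$ to be a large multiple of $(\lambda-\lambda_c)^{-1/y}$ gives $F(\lambda)\gtrsim(\lambda-\lambda_c)^{1/y}$. By monotonicity, $F>0$ for all $\lambda>\lambda_c$.

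*Upper bound.* Let $k$ be maximal with $(\lambda-\lambda_c)e^{ys_{k+1}}\le\beta$, so that $k\approx(\lambda-\lambda_c)^{-1/y}$. Put $\mu:=\mu^\lambda_{s_{k+1}}$. Lemma 4.6 gives
$$\mu(1)\le\mu\big(K(|B|/k)\big)\lesssim k^\epsilon .$$
Cut an arbitrary set at all gaps larger than $k$, and attach the pieces one at a time using (3.2) and Proposition 3.1. For $x>0$ we obtain
$$
\sum_B\lambda^{\#B}W(B)e^{-x|B|}\le\mu(1)\sum_{n\ge0}\Big(\mu\big(K(|B|/k)\big)\sum_{t>k}t^{-1-\epsilon}e^{-xt}\Big)^n .
$$
The bracket is $O(e^{-xk})$. It is therefore at most $\frac12$ for $x=C/k$ with $C$ large, and
$$
z_N(\lambda)\lesssim k^\epsilon e^{CN/k}\qquad\text{for all }N.\tag{5.4}
$$
In particular $F(\lambda)\le C/k$. This proves assertion (2).

### 5.3. Diffusive states

Let $\lambda<\lambda_c$ be close to $\lambda_c$. Write $m^\lambda_s$ for the mass of $\nu^\lambda_s$, and put $a_s:=m^{\lambda_c}_s-m^\lambda_s$. Define $t$ by $(\lambda_c-\lambda)e^{yt}=\beta'$, with $\beta'\le\beta$ a small constant. Lemma 4.6 gives $a_t\gtrsim1$ and $m^\lambda_t\ge\epsilon/2$. Thus $z_\infty(\lambda)\ge\mu_t^\lambda(1)\gtrsim e^{\epsilon t}$.

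For the converse, note that $\nu-\nu^\lambda\ge0$ and $J\ge1$, so
$$\dot a\ge(m^{\lambda_c}+m^\lambda-\epsilon)\,a .$$
While $m^\lambda\ge\epsilon/2$, the rate is at least $\epsilon/6$. As $a\le\epsilon$, the mass $m^\lambda$ drops below $\epsilon/2$ by time $t+O(1)$. The inequality $\dot m\le-\epsilon m+\frac32m^2$ then gives $m^\lambda_s\lesssim e^{-\epsilon(s-t)}$. Hence
$$
z_\infty(\lambda)=\lim_{s\to\infty}e^{\epsilon s}m^\lambda_s\approx e^{\epsilon t}\approx(\lambda_c-\lambda)^{-\epsilon/y}.
$$
Finiteness for all $\lambda<\lambda_c$ follows by monotonicity. This proves assertion (3).

### 5.4. The exponent is anomalous

The definition of $y_s$ gives $y\le\epsilon(2\bar K-1)$. By (4.5), this is less than $\frac12$ and at most $\epsilon(1+9(1-2H)^2)$. It remains to prove that $y>\epsilon$.

*Step 1.* Let $B,D$ be independent copies of $\mathcal A$ under $\mathbf P_{\lambda_c,N}$. In the Gaussian Hilbert space of a two-sided one-dimensional fractional Brownian motion $X$, let $P_-$ and $P_+$ be the projections onto the spans of $\{X_{-b}:b\in B\}$ and $\{X_b:b\in D\}$. Then
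$$
\frac{W((-B)\cup D)}{W(B)W(D)}=\det(I-P_+P_-P_+)^{-3/2}\ge e^{\frac32\operatorname{tr}P_-P_+}.
$$
Up to translation, the pair $(B,D)$ is the same as a set of diameter at most $2N$ with one marked point. Jensen's inequality therefore gives
$$
z'_{2N}(\lambda_c)\gtrsim z_N(\lambda_c)^2\exp\big(\tfrac32E\operatorname{tr}P_-P_+\big).\tag{5.5}
$$

*Step 2.* Let $\mathcal J$ be the set of $j$ such that both $B$ and $D$ meet $(2^j,2^{j+1}]$. For $j\in\mathcal J$ choose points $b_j\in B$ and $b_j'\in D$ in this interval, and put
$$e_j:=b_j^{-H}X_{-b_j},\qquad e_j':=(b_j')^{-H}X_{b'_j}.$$
We have $0\le\langle e_i,e_j\rangle\le2^{H-H|i-j|}$, so the Gram matrix of the $e_j$ has bounded norm. Consequently $P_-\gtrsim\sum_je_j\otimes e_j$, and likewise $P_+\gtrsim\sum_je'_j\otimes e'_j$. Since $H<\frac12$ and $b_j/b_j'\in[\frac12,2]$,
$$
\langle e_j,e_j'\rangle=\frac{b_j^{2H}+(b_j')^{2H}-(b_j+b_j')^{2H}}{2(b_jb_j')^H}\gtrsim1 .
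$$
It follows that $\operatorname{tr}P_-P_+\gtrsim\#\mathcal J$.

*Step 3.* Let $t=2^j\le N/12$ be larger than a suitable constant. Consider the sets $B_1\oplus_gB_2$ with
$$|B_1|\in(t,2t],\qquad g\in(2t,4t],\qquad|B_2|\le N/2 .$$
They are distinct, lie in $[0,N]$ and meet $(t,2t]$. By §5.1 and $J\ge1$, their total weight at $\lambda_c$ is at least
$$(z_{2t}-z_t)\cdot2t(4t)^{-1-\epsilon}\cdot z_{\lfloor N/2\rfloor}\gtrsim z_N .$$
So each such $j$ belongs to $\mathcal J$ with probability bounded below, and $E\#\mathcal J\gtrsim\log N$. By (5.3) and (5.5), $N^{\epsilon+y}\gtrsim N^{2\epsilon+c'}$ for some $c'>0$. Hence $y>\epsilon$, and Theorem 2.1 is proved. ∎

## 6. Near the critical point

*Proof of Theorem 2.2.* As before, $S=\log2N$.

*Step 1.* We show that $\nu_S^{\lambda_N}$ converges when $|\gamma|$ is small. For $t\le0$ put $\xi^N_t:=\nu^{\lambda_N}_{S+t}-\nu_{S+t}$. Lemma 4.6 and Proposition 4.4 give $\|\xi^N_t\|_V\lesssim e^{yt}$. They also give, for each fixed $T$,
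$$
\limsup_{N\to\infty}\big\|\xi^N_{-T}-2^y\lambda_c\gamma\,c_*e^{-yT}p^*\big\|\lesssim e^{-2yT}.
$$

The difference $\zeta:=\xi^{N'}-\xi^N$ solves (4.8) along $\nu_{S+t}$, with the source
$$Q_{\tau(S+t)}(\xi^N_t+\xi^{N'}_t,\zeta_t)+\varrho_t .$$
The remainder $\varrho_t$ comes from replacing $\nu$ and $\tau$ at time $\log2N'+t$ by their values at time $S+t$. By Lemma 4.1 and Proposition 4.4, $\sup_{[-T,0]}\|\varrho_t\|\to0$ as $N,N'\to\infty$. Thus (4.12) yields
$$
e^{-yt}\|\zeta_t\|\lesssim e^{-yT}+\int_{-T}^te^{yu}\big(e^{-yu}\|\zeta_u\|\big)\,du+o(1),\qquad-T\le t\le0 .
$$
Gronwall's inequality gives $\limsup\|\zeta_0\|\lesssim e^{-yT}$. Since $T$ is arbitrary, $\nu^{\lambda_N}_S$ is Cauchy in $\|\cdot\|$. It is also tight, so it converges weakly.

*Step 2.* We have $\nu_S^{\lambda_N}=e^{\gamma\#B/N^y}\nu_S$. By Step 1, the joint distributions of $(B,\#B/N^y)$ under $\nu_S$ are tight. Their Laplace transforms in the second variable, tested against bounded continuous functions of $B$, converge for $\gamma$ near $0$. Hence these distributions converge weakly, and the first marginal of the limit is $\nu^*$.

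Restrict to the continuity set $\{|B|\le\frac12\}$, normalize, and dilate by $2$. This gives the convergence of $(\mathcal A/N,\#\mathcal A/N^y)$ under $\mathbf P_{\lambda_c,N}$ to a pair $(\mathcal Z,L)$. The law of $\max\mathcal Z$ is read off from (5.2).

*Step 3.* For finite $B\in\mathcal K$, let $\mathbf Q_B$ be the law on $C([0,1],\mathbb R^3)$ of $X$ conditioned to vanish on $B$. Comparing two sets with their union in Lemma A.1 gives
$$\sup|G_B-G_{B'}|\le\rho(B,B')^{2H}.$$
The variances of the increments are at most $|t-t'|^{2H}$, so these laws are tight. Thus $B\mapsto\mathbf Q_B$ extends weakly continuously to $\mathcal K$, which defines the conditioning on a compact set. By self-similarity, the rescaled path has conditional law $\mathbf Q_{\mathcal A/N}$. This proves the convergence for $\gamma=0$.

*Step 4.* For any $\gamma>0$, (5.4) applies to $\lambda_N$ with $k$ comparable to $N$. Therefore
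$$
\sup_N\mathbf E_{\lambda_c,N}\,e^{\gamma\#\mathcal A/N^y}=\sup_N\frac{z_N(\lambda_N)}{z_N(\lambda_c)}<\infty .
$$
The density of $\mathbf P_{\lambda_N,N}$ with respect to $\mathbf P_{\lambda_c,N}$ is proportional to $e^{\gamma\#\mathcal A/N^y}$. Uniform integrability now gives the convergence for all $\gamma\in\mathbb R$. Together with Theorem 2.1(1), it also gives assertion (1). ∎

## 7. Near the critical dimension

*Proof of Theorem 2.3.* Fix $d\ge3$, and let $\epsilon=dH-1>0$ be small. The smallness of $\epsilon$ replaces the explicit constants of §3 and §4. In Steps 1 and 3, constants depend only on $d$.

*Step 1.* The bound (3.3) holds for all $H<\frac12$. Since $\psi$ is bounded and $\Omega(\infty)<\infty$, we have $\omega(\delta)\lesssim\delta^{2H}$, and $\omega(\delta)\lesssim\log(1+\delta)$ for $\delta\ge1$. Put $\kappa:=1/d$. Then Proposition 3.1 holds with $\rho^\kappa$ in place of $\sqrt\rho$, with some constant $A$, and with $K(x)=C(1+x)^q$ for some $C,q$.

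Replace the square roots in the definition of $\mathcal F$ by $\kappa$-th powers, and put
$$V(B):=(1+|B|)^{q+1},\qquad g(B):=|B|^{\kappa/2}+|B|^{q+1}.$$
Then $V\approx1+g$, and Lemma 4.1 holds with the same proof and with $|\tau-\tau'|^\kappa$. We also have
$$J(B/\tau,D/\tau)\le1+Cg(B)+Cg(D).$$

Let $\xi$ be a positive solution of (4.8), or of (4.3) with $\bar\nu=\xi$. By Lemma 4.1, the ratio $x:=\xi(g)/\xi(1)$ satisfies
$$
\dot x\le-\tfrac\kappa2x+C\,\bar\nu(1+g)\,(1+x).
$$
While $m\le\epsilon$, it follows that $\nu^\lambda_s(g)\le C'\epsilon m_s$, and hence
$$m^2\le\dot m+\epsilon m\le(1+O(\epsilon))m^2\le\tfrac32m^2 .$$
This proves Lemma 4.2, with the bound $\nu^\lambda_s(g)\le C'\epsilon m_s$ in place of the bounds on $M_s$. We make the same replacement in the definition of admissibility. The inequality for $x$ then gives $p_s(g)\lesssim\epsilon$.

*Step 2.* In Lemma 4.3 the matrix is now
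$$\mathbf M=-\operatorname{diag}(\kappa,2\kappa)+O(\epsilon),$$
so the lemma holds with $\eta=\kappa/2$. The moment inequality in Step 3 of Proposition 4.4 becomes
$$\frac d{ds}\xi_s(g)\le-\frac\kappa4\,\xi_s(g)+O(\xi_s(1)).$$
Also $y=O(\epsilon)<\frac12$. The remaining arguments of §4.4, §5 and §6 use only these facts, and apply with $d/2$ in place of $3/2$ as the power of the determinant.

*Step 3.* Let $m:=\nu^*(1)$ and $\pi:=\nu^*/m$. Taking masses in the stationary equations gives
$$
\epsilon=m\,Q_1(\pi,\pi)(1),\qquad y+\epsilon=2m\,Q_1(\pi,p^*)(1).\tag{7.1}
$$
By Step 1, $\pi(g)+p^*(g)\lesssim\epsilon$ and $m=\epsilon+O(\epsilon^2)$.

The Hölder estimate bounds $|J(B,D)-J(B,o)-J(o,D)+1|$ by a multiple of $|B|^\kappa K(|B|)$, and also by a multiple of $|D|^\kappa K(|D|)$. Their geometric mean is $O(g(B)g(D))$. Put
$$j(B):=\tfrac12\big(J(B,o)+J(o,B)\big)-1 .$$
Then $Q_1(\pi,p^*)(1)=1+\pi(j)+p^*(j)+O(\epsilon^2)$, and similarly for $Q_1(\pi,\pi)(1)$. So (7.1) gives
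$$
y=\epsilon+2\epsilon\,\big(p^*(j)-\pi(j)\big)+O(\epsilon^3).\tag{7.2}
$$

In integrated form, the stationary equations are
$$
\pi=m\int_0^\infty T_tQ_1(\pi,\pi)\,dt,\qquad p^*=2m\int_0^\infty e^{-yt}\,T_tQ_1(\pi,p^*)\,dt .
$$
We have $\|\pi-\delta_o\|+\|p^*-\delta_o\|\lesssim\epsilon$. By Lemma 4.1, both $Q_1$ terms equal $\delta_{\{0,1\}}+O(\epsilon)$ in $\|\cdot\|$. The function $j(e^{-t}\cdot)$ vanishes at $o$ and lies in $\mathcal F(Ce^{-\kappa t},0)$. Therefore
$$\pi(j)=\epsilon I+O(\epsilon^2),\qquad p^*(j)=2\epsilon I+O(\epsilon^2),\qquad I:=\int_0^1j(\{0,t\})\frac{dt}t .$$
Finally, $j(\{0,t\})=(1-\vartheta_H(t)^2)^{-d/2}-1$, where $\vartheta_H(t)=(1+t^{2H}-(1+t)^{2H})/(2t^H)$. Replacing $H$ by $1/d$ changes $I$ by $O(\epsilon)$. Substitution in (7.2) completes the proof. ∎

## Appendix A. Stable processes and fractional Brownian motion

Let $H=\frac12-\sigma\in(0,\frac12)$, and let $X$ be a two-sided one-dimensional fractional Brownian motion. For a finite set $B\ni0$, let $G_B$ be its covariance given $X|_B$. Let $G_+$ be its covariance on $(0,\infty)$ given $X|_{(-\infty,0]}$. Let $Y$ be the symmetric $(1+2H)$-stable process on $\mathbb R$, with hitting times $T_B$. We use three classical facts.

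1. The process $Y$ hits points. After a linear time change, the Green function of $Y$ killed at $0$ is $\frac12(|x|^{2H}+|x'|^{2H}-|x-x'|^{2H})$; see [11].

2. Started from $x>0$, the process $Y$ enters $(-\infty,0]$ at $-w$ with probability density (see [8])
$$
\mathsf P(x,w)=\frac{\sin\pi\sigma}\pi\,\frac{(x/w)^{1-\sigma}}{x+w},\qquad w>0.\tag{A.1}
$$

3. The Mandelbrot–Van Ness representation [10, 13] gives
$$
G_+(x,x')=c_H^2\int_0^{x\wedge x'}(x-v)^{-\sigma}(x'-v)^{-\sigma}dv,\qquad c_H^2:=\frac{\Gamma(2-2\sigma)\cos\pi\sigma}{\Gamma(1-\sigma)^2}.\tag{A.2}
$$

By the reflection and product formulas for $\Gamma$,
$$
\frac1{G_+(1,1)}=\frac{\Gamma(1-\sigma)\Gamma(1+2\sigma)}{\Gamma(1+\sigma)}=\prod_{n\ge1}\Big(1+\frac{2\sigma^2}{(n-\sigma)(n+2\sigma)}\Big)\le e^{\pi^2\sigma^2/3}.\tag{A.3}
$$

**Lemma A.1.** *Let $0\in B\subset B'$ be finite, with every point of $B'$ within distance $\delta$ of $B$. Then $R:=G_B-G_{B'}$ satisfies*
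$$0\le R(x,x')\le(\delta\wedge|x|\wedge|x'|)^{2H}.$$
*If $B'\subset(-\infty,0]$, then $R(x,x')=\int_0^\infty\mathsf P(x,w)R(-w,x')\,dw$ for $x>0$.*

*Proof.* By the strong Markov property, the Green function of $Y$ killed on $B$ differs from $G_{\{0\}}(x,\cdot)$ by a linear combination of the functions $G_{\{0\}}(b,\cdot)$, $b\in B$. It also vanishes on $B$. These two properties characterize $G_B$, so the two kernels coincide.

It follows that
$$0\le G_B(x,x')\le G_B(x,x)\le\operatorname{dist}(x,B)^{2H},\qquad R(x,x')=E_xG_B(Y_{T_{B'}},x').$$
These relations and $R\le G_B$ give the bounds on $R$. The last assertion is the strong Markov property at the entrance time of $(-\infty,0]$. ∎

## Appendix B. Numerical inequalities

**Lemma B.1.** *For $0<\sigma<\frac16$ the following hold.*

1. *In the notation of §3, $c^2\le1.06\sigma^2$ and $c^2(E\chi^{1/4})^2\le0.77\sigma^2$.*
2. *The inequalities (4.5) hold.*
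3. *Both eigenvalues of the matrix (4.10) are negative.*

*Proof.* (1) With $x=\pi\sigma$,
$$
\frac{c^2}{\sigma^2}=\frac{\sec x-\cos x}{x^2}\cdot\frac{\Gamma(2-\sigma)^2}{\Gamma(2-2\sigma)} .
$$
The first factor has non-negative Taylor coefficients and is less than $1.053$ at $\sigma=\frac16$. The second is at most $1$ by log-convexity. This gives the first bound.

The function $\Gamma(\frac74-\sigma)^2/\Gamma(2-2\sigma)$ increases for $\sigma<\frac14$, since $\Gamma'/\Gamma$ is increasing. It is less than $0.882$ at $\frac16$. Also $\Gamma(\frac54)^2<0.822$. The product $1.053\cdot0.882\cdot0.822$ is less than $0.77$.

(2) and (3). We have $r=\frac12-\frac83\sigma$ and $\Delta=\frac12+\frac73\sigma$. Put
$$
a:=\frac A{\sigma^2},\qquad b:=\frac{e^{5\sigma^2}}{1-7.2\sigma^2},\qquad\Theta:=\bar P+\frac{1+\epsilon}{\Delta^{3/2}} .
$$
The function $b$ increases, while $\bar M$ and $\Theta$ decrease. The function $a$ increases, because with $z=4\sigma$,
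$$\log a=\text{const}+\log\Big(1-\frac z2\Big)+2\sum_{k\ge1}\frac{z^k}{k(k+1)} .$$
Since $e^{5\sigma^2}\le1+5.4\sigma^2$, we have
$$\bar K-1\le\sigma^2\big(5.4+ab\sqrt{\bar M}\big),\qquad\det\mathbf M=2\Delta\sigma\big(\tfrac76-r\sigma a\Theta\big).$$
Define $E_1:=\epsilon\sigma\,(5.4+ab\sqrt{\bar M})$ and $E_2:=r\sigma a\Theta$. The table lists upper bounds on five intervals. They come from evaluating the monotone functions at endpoints and maximizing the quadratics $\epsilon\sigma$ and $r\sigma$.

| range of $\sigma$ | $a$ | $b$ | $\sqrt{\bar M}$ | $\Theta$ | $\epsilon\sigma$ | $r\sigma$ | $E_1$ | $E_2$ |
|---|---|---|---|---|---|---|---|---|
| $(0,\,0.04]$ | 10.92 | 1.020 | 1 | 5.66 | 0.0152 | 0.0158 | 0.26 | 0.98 |
| $[0.04,\,0.07]$ | 11.76 | 1.063 | 0.815 | 4.20 | 0.0203 | 0.0220 | 0.32 | 1.09 |
| $[0.07,\,0.1]$ | 12.80 | 1.133 | 0.688 | 3.40 | 0.0209 | 0.0235 | 0.33 | 1.03 |
| $[0.1,\,0.125]$ | 13.88 | 1.219 | 0.565 | 2.76 | 0.0200 | 0.0234 | 0.30 | 0.90 |
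| $[0.125,\,1/6)$ | 16.45 | 1.437 | 0.459 | 2.30 | 0.0157 | 0.0209 | 0.26 | 0.80 |

In every row $E_1<\frac13$, which gives $\epsilon\bar K<r$. In every row $5.4+ab\sqrt{\bar M}<17$, which gives the bound on $\bar K$. The last row gives $K(8)\le1+73\sigma^2$. As $\epsilon\sigma\le\frac1{48}$,
$$
10\epsilon K(8)-4(1+\epsilon)\le-1-18\sigma+\tfrac{730}{48}\sigma<0 .
$$
This proves (2).

Finally, $E_2<\frac76$ gives $\det\mathbf M>0$. The off-diagonal entries of $\mathbf M$ are positive and its lower right entry is negative. Hence its upper left entry is negative too, and its eigenvalues are real and negative. ∎

## References

[1] P. W. Anderson, G. Yuval and D. R. Hamann. Exact results in the Kondo problem. II. *Phys. Rev. B* 1, 1970.

[2] F. Caravenna and J.-D. Deuschel. Pinning and wetting transition for (1+1)-dimensional fields with Laplacian interaction. *Ann. Probab.* 36, 2008.

[3] M. Cranston, L. Koralov, S. Molchanov and B. Vainberg. A solvable model for homopolymers and self-similarity near the critical point. *Random Oper. Stoch. Equ.* 18:73–95, 2010.

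[4] M. Cranston, S. Molchanov and N. Squartini. Point potential for the generator of a stable process. *J. Funct. Anal.* 266:1238–1256, 2014.

[5] F. David, B. Duplantier and E. Guitter. Renormalization theory for interacting crumpled manifolds. *Nucl. Phys. B* 394, 1993. arXiv:hep-th/9211038.

[6] P. J. Fitzsimmons and L. Li. On the Dirichlet form of three-dimensional Brownian motion conditioned to hit the origin. *Sci. China Math.* 62, 2019.

[7] G. Giacomin. *Random Polymer Models*. Imperial College Press, 2007.

[8] A. E. Kyprianou and J. C. Pardo. *Stable Lévy Processes via Lamperti-Type Representations*. Cambridge University Press, 2022.

[9] L. Li and X. Li. Dirichlet forms and polymer models based on stable processes. arXiv preprint, 2019.

[10] B. B. Mandelbrot and J. W. Van Ness. Fractional Brownian motions, fractional noises and applications. *SIAM Rev.* 10:422–437, 1968.

[11] M. B. Marcus and J. Rosen. *Markov Processes, Gaussian Processes, and Local Times*. Cambridge University Press, 2006.

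[12] G. Menon, B. Niethammer and R. L. Pego. Dynamics and self-similarity in min-driven clustering. arXiv:0807.4473.

[13] Yu. Mishura. *Stochastic Calculus for Fractional Brownian Motion and Related Processes*. Springer, 2008.

[14] M. Nakashima. Feynman–Kac formula for the heat equation with a one-center point interaction in $d=3$. arXiv:2606.11677.

[15] I. Norros and E. Saksman. Local independence of fractional Brownian motion. arXiv:0711.4809.

[16] H. A. Pinnow and K. J. Wiese. Interacting crumpled manifolds. arXiv:cond-mat/0110011.

[17] J. Poisat. Ruelle–Perron–Frobenius operator approach to the annealed pinning model with Gaussian long-range correlated disorder. arXiv:1211.4816.

[18] K. Polovnikov, S. Nechaev and M. V. Tamm. Effective Hamiltonian of topologically stabilized polymer states. arXiv:1707.07153.
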